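\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}

\title{The limit law of the extinction time for synchronous\\ majority dynamics on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(T_N\) be the extinction time of a filled \(N\times N\) square under synchronous four-neighbour majority dynamics on \(\Z^2\) with fair ties. Yang and Zhong showed that \(T_N\) is of order \(N^2\) and left open whether \(T_N/N^2\) converges. We prove that \((T_N-N^2/2)/N^{3/2}\) converges in law, with all moments, to \(\sigma\max(Z_1,Z_2)\). Here \(Z_1,Z_2\) are independent standard Gaussians, and \(\sigma\) is expressed through anisotropic curve-shortening flow. The worst-case mean recovery time is therefore \(N^2/2+(\sigma/\sqrt\pi+o(1))N^{3/2}\). We obtain the corresponding limit law for the dilates of every convex body, together with a concentration inequality and a shape theorem. Under Poisson clocks the limit law is Gaussian, which confirms the \(N^{3/2}\) window conjectured by Lacoin, Simenhaus, and Toninelli for the zero-temperature Ising model.
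\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Under zero-temperature majority dynamics, a planar droplet loses area at an essentially constant mean rate for as long as it stays in one piece. This suggests that its lifetime is proportional to its area, with fluctuations given by a martingale. The obstacle is that the droplet can split, after which each piece loses area at the full rate. To identify the fluctuations, one must control splitting until the droplet is far smaller than it was initially.

In each round of the synchronous dynamics, every site of \(\Z^2\) looks at its four neighbours. It becomes occupied if at least three are occupied, becomes vacant if at most one is, and otherwise follows an independent fair coin. The \emph{extinction time} is the first time at which no site is occupied. We write \(T_N\) for the extinction time of the square \(\{0,\ldots,N-1\}^2\). We write \(\tau(N)\) for the largest mean extinction time among sets whose smallest enclosing square has side \(N\). In the \emph{clock dynamics}, each site applies the same rule at the rings of its own rate-one Poisson clock. This is the zero-temperature stochastic Ising model.

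Fat\`es, Marcovici, and Taati~\cite{fmt} obtained \(\tau(N)=O(N^3)\) and conjectured the order \(N^2\). Yang and Zhong~\cite[Theorem~1.1]{yz} proved the conjecture by transferring the clock estimates of~\cite{fss,cmst}. They showed that \(\tau(N)=\EE T_N\), and that \(AN^2<T_N\le BN^2\) with probability \(1-O(e^{-dN})\) for some positive constants \(A,B,d\). They asked whether \(T_N/N^2\), or its mean, converges~\cite[Section~5]{yz}. For the clock dynamics, Lacoin, Simenhaus, and Toninelli~\cite{lst,lst2} proved that the extinction time of a large droplet is asymptotic to half its area. For convex droplets of diameter \(N\), they conjectured a window of order \(N^{3/2}\)~\cite[after Theorem~2.2]{lst}.

Our results involve the curve-shortening flow proposed by Spohn~\cite{spohn}. In this flow, a boundary point with normal angle \(\theta\) moves inward with speed equal to its curvature times
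\[
 a(\theta)=\frac1{2(|\cos\theta|+|\sin\theta|)^2}.
\]
For a convex body \(D\subset\R^2\), that is, a compact convex set with nonempty interior, let \((D_t)\) be the flow started from \(D\). It is defined precisely in Section~\ref{sec:flow}, and it vanishes at time \(t_*=|D|/2\). With \((n_1,n_2)\) denoting the unit normal, put
\begin{equation}\label{eq:sigma}
 V(K)=\int_{\partial K}\frac{|n_1n_2|}{|n_1|+|n_2|}\,ds,
 \qquad
 \sigma_D^2=\frac14\int_0^{t_*}V(D_t)\,dt .
\end{equation}
Throughout, \(Z_1,Z_2\) are independent standard Gaussian variables. The first theorem answers the question of~\cite{yz} and determines the next order.

\begin{theorem}[Limit law for the square]\label{thm:square}
Let \(\sigma=\sigma_{[0,1]^2}\). As \(N\to\infty\),
\[
 \frac{T_N-N^2/2}{N^{3/2}}\ \Longrightarrow\ \sigma\max(Z_1,Z_2),
\]
and all moments and exponential moments converge. In particular,
\[
 \tau(N)=\frac{N^2}2+\Bigl(\frac{\sigma}{\sqrt\pi}+o(1)\Bigr)N^{3/2},
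 \qquad
 \operatorname{Var}T_N\sim\Bigl(1-\frac1\pi\Bigr)\sigma^2N^3 .
\]
If \(2w(t)\) is the width of the flow of the unit square at time \(t\), then
\[
 \sigma^2=\int_0^{1/2}w(t)\,dt-\frac18\ \in\ \Bigl[\frac1{24},\frac1{12}\Bigr].
\]
\end{theorem}

The second theorem covers both dynamics and every convex shape, with no smoothness assumption.

\begin{theorem}[Convex droplets]\label{thm:convex}
Let \(D\) be a convex body. Let \(T^{\mathrm{syn}}\) and \(T^{\mathrm{cl}}\) be the extinction times of \(ND\cap\Z^2\) under the synchronous and clock dynamics. Then \(\sigma_D>0\), and
\[
 \frac{T^{\mathrm{syn}}-t_*N^2}{N^{3/2}}\Longrightarrow\sigma_D\max(Z_1,Z_2),
 \qquad
 \frac{T^{\mathrm{cl}}-t_*N^2}{N^{3/2}}\Longrightarrow\sigma_DZ_1 .
\]
There are \(C,c>0\), depending only on \(D\), such that for all large \(N\) the extinction time \(T\) and the occupied set \(\eta_t\) of either dynamics satisfy
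\begin{align}
 \PP\bigl(|T-t_*N^2|\ge s\bigr)&\le C\exp\bigl(-c\min\{s^2/N^3,\,s/N\}\bigr)&&(s\ge0),\label{eq:tail}\\
 \EE\bigl|\eta_t\,\triangle\,(ND_{t/N^2}\cap\Z^2)\bigr|&\le CN^{2-1/50}&&(t\ge0).\label{eq:shape}
\end{align}
\end{theorem}

By~\eqref{eq:tail}, the estimate of~\cite{yz} holds for every \(A<1/2<B\). The clock case proves the window conjecture of~\cite{lst} and shows that the order \(N^{3/2}\) is exact.

Several ingredients come from earlier work. The parity splitting of the synchronous process appears in~\cite{fmt} and in~\cite[Lemma~2.2]{yz}. Chayes, Schonmann, and Swindle~\cite{css} used the constant area drift for a dynamics in which splitting is forbidden; see also~\cite{gbp}. Comparison with auxiliary dynamics that avoid splitting is used in~\cite{lst}. Peres and Winkler~\cite{pw} showed that heat-bath updates preserve increasing densities, and Lacoin~\cite{lacoin} combined this with the FKG inequality for corner-flip dynamics. Our weak form of the flow is the Gauss-map transport of Bogachev and Kolesnikov~\cite{bk}. Its stability proof adapts Kru\v zkov's doubling of variables~\cite{kruzhkov}. The main new observation is that increasing densities survive the removal of detached pieces. They then give both near-convexity and local equilibrium for the droplet at all times.

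\paragraph{Overview of the proof.}
Section~\ref{sec:area} reduces the problem to single-site schedules and proves the upper tail. Section~\ref{sec:prune} constructs a smaller, \emph{pruned} process that discards pieces as they break off. Section~\ref{sec:flow} shows that this process follows the flow with a polynomially small error. In Section~\ref{sec:limit} we deduce that the discarded area is \(o(N^{3/2})\), and apply the martingale central limit theorem. Constants \(C,c\) depend only on \(D\) and may change from line to line, and \(N\) is always large.

\section{Single-site schedules and the area martingale}\label{sec:area}

We identify a finite occupied set \(\eta\) with its indicator function. Let \(j_\eta(v)\) be the number of occupied neighbours of \(v\). An \emph{update} at \(v\) makes it occupied with probability \(f(j_\eta(v))\), where \(f(0)=f(1)=0\), \(f(2)=1/2\) and \(f(3)=f(4)=1\). Put
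\[
 g(\eta,v)=f(j_\eta(v))-\eta(v).
\]
The \emph{energy} \(H(\eta)\) is the number of edges between \(\eta\) and its complement. The \emph{box} of \(\eta\) is the smallest rectangle containing it. An update cannot increase the energy or enlarge the box, and updates with a common coin preserve inclusion. If \(g(\eta,v)\ne0\), then \(v\) disagrees with at least two neighbours. Hence \(\|g(\eta,\cdot)\|_1\le H(\eta)\).

Fix a square of side \(O(N)\) containing all the initial states used below; only its sites need updating. Besides the clock schedule, we use the two \emph{scan schedules}. Colour the sites as a chessboard. A scan updates the sites of one colour, called \emph{active}, one at a time in a fixed order. The active colour alternates, and either colour may start. The state at time \(t\) is the state after \(\lfloor t\rfloor\) scans.

\begin{proposition}[Single-site schedules]\label{prop:single}
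For the clock schedule and for each scan schedule, the process started from \(ND\cap\Z^2\) satisfies~\eqref{eq:tail}, \eqref{eq:shape} and \((T-t_*N^2)/N^{3/2}\Rightarrow\sigma_DZ_1\). Moreover, \(\sigma_D>0\).
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:convex} from Proposition~\ref{prop:single}]
Only the synchronous case remains. Run both scan schedules from \(ND\cap\Z^2\), and let a site updated in scan \(k\) use its coin from synchronous round \(k\). The two schedules read disjoint sets of coins, so their extinction times \(T',T''\) are independent. By induction, after scan \(k\) each process agrees on its active colour with the synchronous state at round \(k\). This gives~\eqref{eq:shape}. If the active colour is empty after a scan, the next scan empties the other colour. Therefore
\[
 T^{\mathrm{syn}}\le\max(T',T'')\le T^{\mathrm{syn}}+1,
\]
which gives~\eqref{eq:tail} and the limit law.
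\end{proof}

\subsection{Droplets and their boundary paths}

From now on, a \emph{droplet} is a nonempty finite connected set that meets every row and every column in an interval. We view sites as unit cells, and write \(n\) for the width plus the height of the box. A connected set has \(H\ge2n\), with equality exactly when it is a droplet.

The \emph{northeast closure} of a droplet \(\zeta\) consists of the sites of its box lying weakly below and to the left of some site of \(\zeta\). Its upper boundary is the \emph{northeast path} \(\gamma_0,\ldots,\gamma_n\), which runs from the northwest corner of the box to the southeast corner. Put \(\omega_i=1\) if step \(i\) goes down and \(\omega_i=0\) if it goes right, and let \(S_i=\omega_1+\cdots+\omega_i\). Then \(\omega_1=0\) and \(\omega_n=1\). Rotations define three more closures and paths.

A northeast \emph{convex corner} is an occupied site whose north and east neighbours are vacant. A northeast \emph{concave corner} is a vacant site whose south and west neighbours are occupied. We use the standard description of a droplet as its box with a Young diagram removed at each corner. It gives the following facts.
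\begin{itemize}
\item A droplet is the intersection of its four closures.
\item Its northeast convex and concave corners correspond to the turns \((\omega_i,\omega_{i+1})=(0,1)\) and \((1,0)\), respectively. The corner site is
\begin{equation}\label{eq:corner}
 z_i=\gamma_i-\tfrac12(\omega_{i+1}-\omega_i)(1,1).
\end{equation}
\item Filling a concave corner swaps these two steps and leaves the other three paths unchanged. Every larger droplet with the same box is reached by such fillings.
\end{itemize}

A \emph{neck} is an occupied site with exactly two occupied neighbours, lying opposite each other. Let \(\nu(\zeta)\) be the number of necks. For a droplet with at least two sites, inspection of the possible neighbourhoods gives
\begin{equation}\label{eq:g}
 2g(\zeta,v)=\#\{\text{concave corners at }v\}-\#\{\text{convex corners at }v\}-\one\{v\text{ is a neck}\}.
\end{equation}
Since \(\sum_{i<n}(\omega_{i+1}-\omega_i)=1\) on each of the four paths,
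\begin{equation}\label{eq:drift}
 \sum_vg(\zeta,v)=-2-\nu(\zeta)/2 .
\end{equation}
For a single site the sum is \(-1\).

Call \(\eta\) \emph{tight} if \(H(\eta')\ge H(\eta)\) for every finite \(\eta'\supset\eta\).

\begin{lemma}[Tight sets]\label{lem:tight}
\leavevmode
\begin{enumerate}
\item[(a)] Droplets are tight, and updates preserve tightness.
\item[(b)] The components of a tight set are droplets whose boxes are disjoint and nonadjacent. If two of these boxes have a common neighbouring site, they either touch at a corner or face each other across exactly one site.
\item[(c)] A nonempty tight set with \(\iota\) isolated sites satisfies \(\sum_vg(\eta,v)\le-2+\iota\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A superset of a droplet meets every row and column of its box, so has energy at least \(2n\). Adding a site without increasing the energy clearly preserves tightness. Suppose instead that an update removes \(v\), and let \(\eta'\supset\eta\setminus v\). If \(v\in\eta'\), then \(H(\eta')\ge H(\eta)\ge H(\eta\setminus v)\). Otherwise \(j_{\eta'}(v)\ge j_\eta(v)\), so
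\[
 H(\eta')\ge H(\eta'\cup v)-H(\eta)+H(\eta\setminus v)\ge H(\eta\setminus v).
\]

(b) If the components \(\xi_i\) have boxes \(R_i\), then
\[
 H(\eta)=\sum_iH(\xi_i)\ge\sum_iH(R_i)\ge H\Bigl(\bigcup_iR_i\Bigr)\ge H(\eta).
\]
Equality throughout gives the first assertion. Two boxes with a common neighbour either touch at a corner, or face each other across a gap of width one and some length \(q\ge1\). Adding the gap to \(\bigcup_iR_i\) lowers the energy by at least \(2q-2\), so \(q=1\).

(c) By tightness, a vacant site has at most two occupied neighbours. Call it a \emph{bridge} if it has two, in different components. By (b), at most two bridges join a given pair of components. Filling a bridge preserves tightness, merges two components, and leaves the bridges between other pairs as bridges. By induction, a tight set with \(k\) components has at most \(2(k-1)\) bridges. The sum of \(g\) equals the total of the sums for the separate components, plus \(1/2\) per bridge. By~\eqref{eq:drift} it is at most \(-2k+\iota+k-1\le-2+\iota\).
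\end{proof}

\subsection{The martingale decomposition}

The next lemma allows whole components to be discarded after an update, by a rule depending on the current state. Let \(L_t\) be the number of sites discarded by time \(t\). Discarding a component with \(n=m\) removes at most \(m^2\) sites and lowers the energy by at least \(2m\). Thus \(L_t=O(N^2)\) whenever the initial energy is \(O(N)\).

\begin{lemma}[Common drift and variance]\label{lem:mart}
Let \((\zeta_t)\) be such a process, with a clock or scan schedule and \(H(\zeta_0)=O(N)\). There are centred martingales \(M_t(v)\) such that
\begin{equation}\label{eq:decomp}
 \Bigl\|\zeta_t-\zeta_0-\int_0^tg(\zeta_s,\cdot)\,ds-M_t(\cdot)\Bigr\|_1\le C(N+L_t).
\end{equation}
Their sum \(M_t=\sum_vM_t(v)\) changes by at most \(1\) at each update. Its predictable quadratic variation is
\begin{equation}\label{eq:qv}
 \langle M\rangle_t=\int_0^t\|g(\zeta_s,\cdot)\|_1\,ds+O(N+L_t).
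\end{equation}
\end{lemma}

\begin{proof}
For clocks, let \(M_t(v)\) be the compensated sum of the changes made by updates at \(v\). These changes have size one and occur at rate \(|g(\zeta_s,v)|\), which proves both formulas.

For scans, let \(\varepsilon_k(v)\) be the value assigned to \(v\) in scan \(k\) minus its conditional mean. It is \(\pm1/2\) at a tie and zero otherwise, and we set it to zero at inactive sites. Put \(\varepsilon_0(v)=-g(\zeta_0,v)\) at the sites inactive in the first scan, and \(\varepsilon_0(v)=0\) elsewhere. Suppose that \(v\) is active in scan \(k\), and that neither it nor a neighbour is discarded during that scan. Then its neighbours do not change, so
\[
 \zeta_k(v)-\zeta_{k-1}(v)=g(\zeta_{k-1},v)+\varepsilon_k(v),\qquad g(\zeta_k,v)=-\varepsilon_k(v).
\]
Use the first identity for the active colour and the second, one scan earlier, for the inactive colour. We obtain
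\[
 \zeta_k-\zeta_{k-1}=g(\zeta_{k-1},\cdot)+\varepsilon_{k-1}+\varepsilon_k ,
\]
up to errors whose \(\ell^1\) norms sum to \(O(L_t)\) over \(k\le t\). Each \(\|\varepsilon_k\|_1\) is \(O(N+L_k)\). Summation gives~\eqref{eq:decomp} with \(M_t(v)=2\sum_{1\le k\le t}\varepsilon_k(v)\).

Each tie contributes \(1\) to the quadratic variation, so \(\langle M\rangle_t=2\sum_{1\le k\le t}\|\varepsilon_k\|_1\). Up to the same errors, \(\|g(\zeta_{k-1},\cdot)\|_1\) equals \(\|\varepsilon_{k-1}\|_1+\|\varepsilon_k\|_1\) plus the number of updates in scan \(k\) that lower the energy. There are \(O(N)\) such updates in total, and~\eqref{eq:qv} follows.
\end{proof}

We use Freedman's inequality~\cite{freedman} and its continuous-time version: if the jumps are at most \(1\) and \(\langle M\rangle_t\le b\), then
\begin{equation}\label{eq:freedman}
 \PP\Bigl(\sup_{u\le t}|M_u|\ge s\Bigr)\le2e^{-s^2/(2b+2s)}.
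\end{equation}

\begin{lemma}[Upper bounds]\label{lem:upper}
For each schedule, the process \((\eta_t)\) started from \(ND\cap\Z^2\) satisfies
\begin{equation}\label{eq:mean}
 \EE|\eta_t|+2\,\EE(T\wedge t)\le2t_*N^2+CN\qquad(t\ge0).
\end{equation}
Also, \(\PP(T-t_*N^2\ge s)\) is at most the right-hand side of~\eqref{eq:tail}.
\end{lemma}

\begin{proof}
By monotonicity we may start instead from the sites whose closed cells meet \(ND\). They form a droplet of area \(2t_*N^2+O(N)\), so all later states are tight. Let \(I\) be the time integral of the number of isolated occupied sites. Lemmas~\ref{lem:tight}(c) and~\ref{lem:mart}, with \(L_t=0\), give
\begin{equation}\label{eq:super}
 |\eta_t|+2(T\wedge t)\le2t_*N^2+M_t+I+CN .
\end{equation}
Removing an isolated site lowers the energy by \(4\), so it happens \(O(N)\) times. Under clocks, each isolated site is removed at rate one. Hence \(I\) is dominated by a sum of \(O(N)\) independent exponential variables of mean one. Under scans, an isolated occupied site cannot have just been updated, and it is removed in the next scan. Hence \(I=O(N)\).

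Taking expectations gives~\eqref{eq:mean}. For the tail, apply~\eqref{eq:super} at \(t=t_*N^2+s\), and use~\eqref{eq:freedman} with \(b=CN(t+1)\).
\end{proof}

\section{A pruned process with an increasing law}\label{sec:prune}

Call a rectangle \emph{thin} if it has only one row or only one column. Fix a total order on rectangles in which the thin ones come first, and the others follow by increasing perimeter. An update turns a droplet into a tight set with at most two components. If there are two, \emph{pruning} discards the one whose box comes first in the order. If only a single site remains, pruning discards that site too. The \emph{pruned process} \((\zeta_t)\) applies pruning after every update. Its state is always empty or a droplet with at least two sites.

\subsection{Increasing laws}

A law \(\mu\) on droplets and the empty set is \emph{increasing} if \(\mu(\zeta)\le\mu(\zeta')\) whenever \(\zeta\subset\zeta'\) are droplets with the same box.

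\begin{lemma}[Pruning preserves increasing laws]\label{lem:increasing}
An update at a fixed site, followed by pruning, maps increasing laws to increasing laws.
\end{lemma}

\begin{proof}
Extend \(\mu\) by zero to all subsets of the fixed square. Suppose that \(\xi\subset\eta\) and \(\mu(\xi)>0\). Then \(H(\xi)\le H(\eta)\) by tightness. If equality holds and \(\xi\ne\eta\), then \(\eta\) is a droplet with the same box as \(\xi\), so \(\mu(\xi)\le\mu(\eta)\). Therefore
\[
 \mu_\beta(\eta):=e^{-\beta H(\eta)}\max_{\xi\subset\eta}\mu(\xi)e^{\beta H(\xi)}\ \longrightarrow\ \mu(\eta)\qquad(\beta\to\infty).
\]
We now use the argument of~\cite{pw}. Let \(P_\beta\) be the heat-bath kernel for the weight \(e^{-\beta H}\) at the given site. It is reversible and monotone, and it converges to the update kernel \(P\). The function \(\mu_\beta e^{\beta H}\) is increasing under inclusion, and hence so is \((\mu_\beta P_\beta)e^{\beta H}=P_\beta(\mu_\beta e^{\beta H})\). Letting \(\beta\to\infty\) gives
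\begin{equation}\label{eq:pw}
 \mu P(\eta)\le\mu P(\eta')\qquad\text{if }\eta\subset\eta'\text{ and }H(\eta)=H(\eta').
\end{equation}

Let \(\zeta\subsetneq\zeta'\) be droplets with the same box \(R\). Suppose that \(\mu P(\eta)>0\) and that \(\eta\) is pruned to \(\zeta\). By Lemma~\ref{lem:tight}, \(\eta=\zeta\cup\xi\), where \(\xi\) neither meets nor is adjacent to \(R\). The set \(\zeta'\cup\xi\) has the same energy and the same component boxes as \(\eta\), so it is pruned to \(\zeta'\). Sum~\eqref{eq:pw} over \(\xi\).
\end{proof}

\subsection{The initial state}

A point mass on a rectangle is increasing, but a point mass on a general droplet is not. We get around this by conditioning an increasing law on an event that is not too unlikely. Put \(h=N^{1/2}(\log N)^{-1/4}\).

\begin{lemma}[Initial law]\label{lem:initial}
There is a random set \(\zeta_0\), with an increasing law and contained in a fixed square of side \(O(N)\), and an event \(\mathcal A\) with \(\PP(\mathcal A)\ge e^{-C\sqrt{\log N}}\), such that on \(\mathcal A\)
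\[
 \zeta_0\subset ND\qquad\text{and}\qquad|\zeta_0|\ge2t_*N^2-CNh .
\]
\end{lemma}

\begin{proof}
Let \(D'=\{x:x+[-2h,2h]^2\subset ND\}\). Write the boundary of \(D'-\R_+^2\) as the curve \(u\mapsto(u-\psi(u),-\psi(u))\). The function \(\psi\) is convex, so the numbers \(p_i=\psi(i)-\psi(i-1)\in[0,1]\) are nondecreasing. All but \(O(N)\) of them are \(0\) or \(1\).

Construct a doubly infinite staircase along cell edges, whose \(i\)th step goes down with probability \(p_i\) and right otherwise, independently. Place its initial horizontal part within distance \(1\) of that of the curve. Let \(Y_{\mathrm{NE}}\) be the set of sites below the staircase. Construct three more sets independently for the other directions. Fix an interior point \(x_0\) of \(D\) and a site \(o\) nearest to \(Nx_0\). Let \(\zeta_0\) be the component of \(o\) in the intersection of the four sets, replaced by the empty set if it has fewer than two sites. The rows and columns of the intersection are intervals, so a nonempty \(\zeta_0\) is a droplet.

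Let \(v\) be a northeast concave corner of \(\zeta_0\). Its south and west neighbours force it to belong to the other three sets. Hence it is a concave corner of \(Y_{\mathrm{NE}}\). Swapping the two steps at this corner replaces \(\zeta_0\) by \(\zeta_0\cup v\). This operation is injective, and it does not lower the probability, because \(p_i(1-p_{i+1})\le(1-p_i)p_{i+1}\). The law is therefore increasing.

On each staircase, consider the centred partial sums of the step indicators. Let \(\mathcal A\) be the event that these all stay in \((-h,h)\). On \(\mathcal A\), the four closed quadrants based at a site of the intersection all meet the convex set \(D'+[-2h,2h]^2\). The site therefore lies in that set, and hence in \(ND\). Conversely, the intersection contains every site at distance at least \(Ch\) from the complement of \(ND\). After enlarging \(C\), each such site is joined to \(o\) within the intersection by the cells along a segment. This gives the area bound.

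Finally, put \(F(x)=(1-x^2/h^2)_+^2\). For every centred random variable \(X\) with \(|X|\le1\),
\[
 \EE F(x+X)\ge(1-C/h^2)F(x).
\]
Indeed, if \(|x|\ge0.8h\), then \(F\) is convex on \([x-1,x+1]\). Otherwise \(F(x)\ge0.1\) and \(F''\ge-4/h^2\). Iterate this inequality for the walk killed on leaving \((-h,h)\). Each of the four walks survives with probability at least \(e^{-CN/h^2}\).
\end{proof}

From now on, the pruned process starts from \(\zeta_0\) conditioned on \(\mathcal A\). It uses the same schedule and coins as the process \((\eta_t)\) started from \(ND\cap\Z^2\). Thus \(\zeta_t\subset\eta_t\), and its extinction time \(\widetilde T\) is at most \(T\). Without the conditioning, Lemma~\ref{lem:increasing} shows that the state after any fixed sequence of updates has an increasing law. The conditioning multiplies probabilities, and expectations of nonnegative variables, by at most \(N^{o(1)}\).

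\subsection{Near-convexity and local equilibrium}

For \(\kappa\ge1\), call a droplet \emph{\(\kappa\)-regular} if each of its four paths satisfies
\begin{equation}\label{eq:regular}
 S_j\le\frac{k-j}{k-i}S_i+\frac{j-i}{k-i}S_k+\sqrt{\kappa\min(j-i,k-j)}\qquad(0\le i<j<k\le n).
\end{equation}
Let \(\widehat S\) be the greatest convex minorant of \(S\). Its slopes \(\rho_i=\widehat S_i-\widehat S_{i-1}\) are nondecreasing, with \(\rho_1=0\) and \(\rho_n=1\). Let \(\Delta(\zeta)\) be the maximum, over the four paths, of
\[
 \max_i(S_i-\widehat S_i)+\max_{j<n}\Bigl|\sum_{i\le j}\bigl[(\omega_{i+1}-\omega_i)^2-2\rho_i(1-\rho_i)\bigr]\Bigr|.
\]
The empty set counts as regular and has \(\Delta=0\).

\begin{lemma}[Consequences of an increasing law]\label{lem:static}
If \(\zeta\) has an increasing law and lies in a square of side \(O(N)\), then
\[
 \PP(\zeta\text{ is not \(\kappa\)-regular})\le CN^3e^{-2\kappa},\qquad\EE\Delta(\zeta)\le CN^{7/8}.
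\]
\end{lemma}

\begin{proof}
Condition on the box and consider one path. Filling a corner is injective, so replacing \((\omega_i,\omega_{i+1})=(1,0)\) by \((0,1)\) does not lower the probability of the path.

Condition also on the steps outside \((i,k]\). The remaining path has a density with respect to the uniform law that is nonincreasing in \(S\). Paths with given endpoints form a distributive lattice. By the FKG inequality~\cite{fkg}, the probability that~\eqref{eq:regular} fails is at most its value under the uniform law. This value is at most \(e^{-2\kappa}\), by Hoeffding's inequality for sampling without replacement~\cite{hoeffding}, applied to the shorter of \((i,j]\) and \((j,k]\). A union bound gives the first estimate. Regularity implies \(\delta:=\max_i(S_i-\widehat S_i)\le\sqrt{\kappa n}\), so \(\EE\delta\le C\sqrt{N\log N}\).

For the second estimate, condition only on the box. Let \(e_i\) be the total variation distance between the law of \(\omega\) and its image under the swap of coordinates \(i\) and \(i+1\). The monotonicity above gives
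\[
 e_i=\PP(\omega_i=0,\omega_{i+1}=1)-\PP(\omega_i=1,\omega_{i+1}=0)=\EE(\omega_{i+1}-\omega_i),
 \qquad\text{so}\qquad\sum_ie_i=1 .
\]
Divide \(\{1,\ldots,n\}\) into blocks \(J\) of length \(\ell=\lceil N^{3/4}\rceil\) and a shorter remainder. Put \(e_J=\sum_{i,i+1\in J}e_i\), and let \(\bar\omega_J\) be the average of \(\omega\) over \(J\). A transposition within \(J\) is a product of adjacent swaps, each used at most twice. It therefore changes the law by at most \(2e_J\).

For \(i,j\in J\), put \(Y_{ij}=(\omega_i-\omega_j)^2-2\bar\omega_J(1-\bar\omega_J)\). These variables are bounded, and \(\sum_{i,j\in J}Y_{ij}=0\). Hence the average of \(Y_{ij}Y_{i'j'}\) over quadruples of distinct indices is \(O(1/\ell)\). Any such quadruple can be carried to any other by at most four transpositions. Thus \(|\EE Y_{ij}Y_{i'j'}|\le C(e_J+1/\ell)\) for distinct indices. Expanding the square and applying Cauchy--Schwarz gives
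\[
 \sum_J\EE\Bigl|\sum_{i,i+1\in J}Y_{i,i+1}\Bigr|\le C\sum_J\bigl(\ell\sqrt{e_J}+\sqrt\ell\bigr)\le C\bigl(\sqrt{N\ell}+N/\sqrt\ell\bigr)\le CN^{7/8}.
\]
The average of \(\rho_i\) over \(J\) is within \(\delta/\ell\) of \(\bar\omega_J\), and \(\rho\) is monotone. Therefore
\[
 \sum_J\sum_{i\in J}|\bar\omega_J-\rho_i|\le n\delta/\ell+\ell .
\]
Incomplete blocks and pairs straddling two blocks contribute \(O(\ell+N/\ell)\). These bounds together prove the estimate for \(\Delta\).
\end{proof}

\subsection{The discarded area}

\begin{lemma}[Size of a detached piece]\label{lem:piece}
Suppose that an update disconnects a \(\kappa\)-regular droplet \(\zeta\). Let \(\xi\) be the component that comes first in the pruning order, and let \(m\) be the width plus the height of its box. Then discarding \(\xi\) lowers \(n\) by \(m\), and
\[
 |\xi|\le18\,m\min\Bigl\{\sqrt{\kappa n},\ \frac{\kappa n^2}{|\zeta|}\Bigr\}.
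\]
\end{lemma}

\begin{proof}
The removed site \(v\) had two occupied neighbours, so the update leaves the energy unchanged. This proves the first claim. If the box of \(\xi\) is thin, then \(|\xi|\le m\) and we are done. Otherwise neither box is thin, and \(m\le n/2\). By Lemma~\ref{lem:tight}(b), the two boxes are placed diagonally. By symmetry, assume that the box of \(\xi\) is the northwest one.

Traverse both the northeast and southwest paths of \(\zeta\) from the northwest corner of the box. Let \(W_i\) be the number of down steps among the first \(i\) steps of the southwest path, minus the same number for the northeast path. Thus \(W_i\) counts the sites of the \(i\)th diagonal lying between the paths, and \(W_0=W_n=0\). In both configurations of Lemma~\ref{lem:tight}(b), \(v\) is the only such site on diagonal \(m\). Hence
\[
 W_m=1,\qquad|\xi|\le\sum_{i<m}W_i,\qquad|\zeta|\le\sum_iW_i .
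\]
Applying~\eqref{eq:regular} to both paths gives, for \(i<m<k\),
\[
 \frac{k-m}{k-i}W_i+\frac{m-i}{k-i}W_k\le1+2\sqrt{\kappa m}\le3\sqrt{\kappa m}.
\]
With \(k=n\) we get \(W_i\le6\sqrt{\kappa m}\) for \(i<m\), so \(|\xi|\le6m\sqrt{\kappa m}\). With \(i=0\) we get \(W_k\le3n\sqrt{\kappa/m}\) for \(k>m\). Since \(m\le n/2\), this last bound holds on every diagonal. Thus \(|\zeta|\le3n^2\sqrt{\kappa/m}\), that is, \(\sqrt m\le3\sqrt\kappa\,n^2/|\zeta|\). Both bounds follow.
\end{proof}

We follow the pruned process until \(\overline T=(t_*+1)N^2\), and write \(L=L_{\overline T}\). Let \(G_\kappa\) be the event that the initial state, and the state after every update up to this time, are \(\kappa\)-regular. The schedule is independent of the coins and of \(\zeta_0\), and it has \(O(N^4)\) updates in expectation. Lemma~\ref{lem:static} therefore gives \(\PP(G_\kappa^c)\le N^8e^{-2\kappa}\). The values of \(m\) in Lemma~\ref{lem:piece} sum to \(O(N)\), so \(L\le C\sqrt\kappa\,N^{3/2}\) on \(G_\kappa\). It follows that
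\begin{equation}\label{eq:crude}
 \PP(L>xN^{3/2})\le N^8e^{-cx^2}\quad(x\ge0),\qquad\EE L\le CN^{3/2}\sqrt{\log N}.
\end{equation}

We also need to control necks. For clocks, put \(U=\int_0^{\overline T}\nu(\zeta_s)\,ds\). For scans, let \(U\) count the updates made at necks by time \(\overline T\). Removing a neck disconnects the droplet, so it happens \(O(N)\) times. A neck is removed at rate \(1/2\) under clocks, and with probability \(1/2\) when it is updated in a scan. Hence \(U\) is dominated by a sum of \(O(N)\) independent exponential or geometric variables of mean \(2\), and
\begin{equation}\label{eq:necks}
 \PP(U>CN+s)\le e^{-cs}\qquad(s\ge0).
\end{equation}
Under scans, a neck of \(\zeta_k\), \(k\ge1\), is also a neck at the moment of its update in scan \(k\) or \(k+1\), unless it or a neighbour is discarded during that scan. Here we use that a droplet has no vacant site between two occupied ones.

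Put \(\cE=N+L+U\). For every schedule we now have \(\int_0^{\overline T}\nu(\zeta_s)\,ds\le C\cE\). Equations~\eqref{eq:drift} and~\eqref{eq:decomp} yield the area identity
\begin{equation}\label{eq:area}
 |\zeta_t|=2t_*N^2-2(\widetilde T\wedge t)+M_t+O(Nh+\cE)\qquad(t\le\overline T),
\end{equation}
where \(\langle M\rangle_{\overline T}\le CN^3\) by~\eqref{eq:qv}. The bound~\eqref{eq:crude} just misses \(L=o(N^{3/2})\). We will improve it by showing that the droplet does not become long and thin.

\section{The limiting flow}\label{sec:flow}

For a nonempty compact convex set \(K\), let \(x_K(\theta)\) be the point of \(K\) maximising the scalar product with \((\cos\theta,\sin\theta)\). It is unique for all but countably many \(\theta\). Define a measure \(\Lambda_K\) by
\[
 \Lambda_K(\varphi)=\int_0^{2\pi}\varphi(x_K(\theta))\,a(\theta)\,d\theta,\qquad\Lambda_\emptyset=0 .
\]
If the normal in the first quadrant is written as a multiple of \((\rho,1-\rho)\), then \(a(\theta)\,d\theta\) becomes \(\frac12\,d\rho\) on \([0,1]\). In particular, \(\Lambda_K\) has total mass \(2\).

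A \emph{flow from \(D\)} is a measurable family \((D_t)_{t\ge0}\), consisting of convex bodies for \(t<t_*\) and of the empty set for \(t\ge t_*\), such that
\begin{equation}\label{eq:flow}
 \int_{D_t}\varphi=\int_D\varphi-\int_0^t\Lambda_{D_s}(\varphi)\,ds\qquad\text{for all continuous }\varphi .
\end{equation}
The sets \(D_t\) are then decreasing, with \(|D_t|=2(t_*-t)_+\).

We use two standard facts about convex sets~\cite{schneider}. First, convergence in measure to a convex body implies Hausdorff convergence. Second, under Hausdorff convergence the support points converge in almost every direction, and the surface area measures converge weakly. Thus \(\Lambda_K\) and \(V(K)\) are continuous in \(K\). We write \(\|\varphi\|\) for the \(C^2\) norm.

\subsection{Stability and the size of the flow near extinction}

\begin{lemma}[Stability]\label{lem:stable}
Let \((D_t)\) be a flow, and let \((K_t)_{t\le t_*+1}\) be a random measurable family of compact convex sets, possibly empty. Assume that all these sets lie in a fixed bounded region. Put
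\[
 \mathcal R_t(\varphi)=\EE\Bigl[\int_{K_t}\varphi-\int_{K_0}\varphi+\int_0^t\Lambda_{K_s}(\varphi)\,ds\Bigr].
\]
If \(|\mathcal R_t(\varphi)|\le\alpha\|\varphi\|\) for all \(t\) and \(\varphi\), where \(0\le\alpha\le1\), then
\[
 \EE|K_t\triangle D_t|\le\EE|K_0\triangle D_0|+C\alpha^{1/5}.
\]
\end{lemma}

\begin{proof}
For nonempty compact convex sets \(K,K'\) and almost every \(z\in\R^2\),
\begin{equation}\label{eq:key}
 \Lambda_K(K'+z)+\Lambda_{K'+z}(K)\le2 .
\end{equation}
Indeed, if both \(x_K(\theta)\in K'+z\) and \(x_{K'+z}(\theta)\in K\), then the two sets have the same supporting line in direction \(\theta\). For fixed \(\theta\), this happens only for a null set of \(z\). Fubini's theorem gives~\eqref{eq:key}.

Let \(\chi\) be a smooth probability density supported in the disc of radius \(r\le1\) about the origin, with \(\|\chi\|\le Cr^{-4}\). Put \(\varphi_t=\chi*\one_{D_t}\). By~\eqref{eq:flow}, its time derivative is \(\dot\varphi_t=-\chi*\Lambda_{D_t}\). Both functions have norm at most \(Cr^{-4}\). Integration by parts in time gives
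\[
 \EE\int_{K_t}\varphi_t-\EE\int_{K_0}\varphi_0
 =-\int_0^t\EE\Bigl[\Lambda_{K_s}(\varphi_s)-\int_{K_s}\dot\varphi_s\Bigr]ds
 +\mathcal R_t(\varphi_t)-\int_0^t\mathcal R_s(\dot\varphi_s)\,ds .
\]
The expression in brackets equals
\[
 \int\chi(z)\bigl[\Lambda_{K_s}(D_s+z)+\Lambda_{D_s+z}(K_s)\bigr]\,dz .
\]
It is at most \(2\) by~\eqref{eq:key}, and it vanishes if either set is empty. Now consider
\[
 \Phi_t=\EE\int\chi(z)\,|K_t\triangle(D_t+z)|\,dz=\EE|K_t|+|D_t|-2\,\EE\int_{K_t}\varphi_t .
\]
Using also the test function \(1\), we obtain
\[
 \Phi_t-\Phi_0\le\int_0^t\EE\bigl[4\cdot\one\{K_s\ne\emptyset,D_s\ne\emptyset\}-2\cdot\one\{K_s\ne\emptyset\}-2\cdot\one\{D_s\ne\emptyset\}\bigr]ds+C\alpha r^{-4}.
\]
The integrand is nonpositive. By convexity, \(|D_t\triangle(D_t+z)|\le C|z|\), so \(\Phi_t=\EE|K_t\triangle D_t|+O(r)\). Take \(r=\alpha^{1/5}\), or let \(r\to0\) if \(\alpha=0\).
\end{proof}

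\begin{lemma}[Properties of the flow]\label{lem:flow}
Every convex body \(D\) has a unique flow. It satisfies \(\sigma_D>0\) and \(\operatorname{diam}D_t\le C(t_*-t)^c\) for \(t<t_*\).
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:stable} with \(\alpha=0\). For existence we use~\cite[Theorem~2.1]{lst}, which states the following. Suppose that \(D\) is strictly convex, and that its curvature \(k(\theta)\) is a positive Lipschitz function of the normal angle. Then there is a family of convex curves starting from \(\partial D\), whose support function has time derivative \(-a(\theta)k(\theta,t)\), and which shrinks to a point at time \(|D|/2\). Its curvature is Lipschitz in \(\theta\), and is bounded away from zero and infinity on compact subsets of \([0,|D|/2)\).

Since the element of arclength is \(d\theta/k\), this family satisfies~\eqref{eq:flow}. Approximate a general convex body by such bodies. By Lemma~\ref{lem:stable} their flows are Cauchy in measure, and for \(t<t_*\) the limit is a convex body of area \(2(t_*-t)\). The continuity of \(\Lambda_K\) allows us to pass to the limit in~\eqref{eq:flow}.

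If \(\sigma_D=0\), then almost every \(D_t\) is a rectangle with sides parallel to the axes, and \(\Lambda_{D_t}\) is carried by its corners. These corners lie on four monotone curves, which have zero area. This is impossible, since \(\int_0^{t_*}\Lambda_{D_t}\,dt\) is Lebesgue measure on \(D\).

For the diameter, choose the origin in \(\bigcap_{t<t_*}D_t\). For \(p\ge2\), put \(r_t=\max_{D_t}|x|\) and \(I_t=\int_{D_t}|x|^p\). Polar coordinates give \(I_t\le2|D_t|\,r_t^p/(p+2)\). If \(\theta_0\) is the direction of a farthest point of \(D_t\), then \(|x_{D_t}(\theta)|\ge r_t\cos(\theta-\theta_0)\). Since \(a\ge1/4\), for almost every \(t<t_*\) we have
\[
 -I_t'\ge\frac{r_t^p}4\int_{-\pi/2}^{\pi/2}\cos^p\theta\,d\theta\ge\frac{c\,r_t^p}{\sqrt p}\ge\frac{c'\sqrt p\;I_t}{t_*-t},
\]
with absolute constants \(c,c'>0\). Fix \(p\) so that \(c'\sqrt p\ge2\). Then \(I_t\le C(t_*-t)^2\). Integrating the bound \(-I_u'\ge c\,r_u^p/\sqrt p\) from \(t\) to \(s=(t+t_*)/2\) gives \(I_t\ge c(t_*-s)r_s^p\), because \(r\) is nonincreasing. Hence \(r_s^p\le C(t_*-s)\).
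\end{proof}

\subsection{Convergence of the pruned process}

For a state \(\zeta\) of the pruned process, let \(K(\zeta)\) be \(N^{-1}\) times the convex hull of its cells.

\begin{lemma}[Replacing a droplet by its hull]\label{lem:hull}
With \(K=K(\zeta)\), \(\Delta=\Delta(\zeta)\) and \(\nu=\nu(\zeta)\),
\begin{align}
 \Bigl|N^{-2}\sum_{v\in\zeta}\varphi(v/N)-\int_K\varphi\Bigr|&\le C\|\varphi\|\,\frac{1+\Delta}N,\label{eq:h1}\\
 \Bigl|\sum_vg(\zeta,v)\varphi(v/N)+\Lambda_K(\varphi)\Bigr|&\le C\|\varphi\|\Bigl(\frac{1+\Delta}N+\nu\Bigr),\label{eq:h2}\\
 \bigl|\,\|g(\zeta,\cdot)\|_1-NV(K)\bigr|&\le C(1+\Delta+\nu).\label{eq:h3}
\end{align}
\end{lemma}

\begin{proof}
For the northeast path, put \(\widehat\gamma_i=\gamma_i+(S_i-\widehat S_i)(1,1)\). The polygon \(\widehat\gamma\) has steps \((1-\rho_i,-\rho_i)\). Apart from its horizontal and vertical steps, it is the northeast boundary of \(NK\). The area between \(\gamma\) and \(\widehat\gamma\) is at most \(n\Delta\), and summing over the four paths proves~\eqref{eq:h1}. Each step of \(\widehat\gamma\) contributes \(\rho_i(1-\rho_i)\) to \(NV(K)\). By~\eqref{eq:g}, the path contributes \(\frac12\sum_i(\omega_{i+1}-\omega_i)^2\) to \(\|g(\zeta,\cdot)\|_1\). This proves~\eqref{eq:h3}.

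For~\eqref{eq:h2}, put \(\phi(x)=\varphi(x/N)\). The northeast path contributes \(-A/2\) to the sum and \(\widehat A/2\) to \(\Lambda_K(\varphi)\), where
\[
 A=\sum_{i<n}(\omega_{i+1}-\omega_i)\phi(z_i),\qquad
 \widehat A=\sum_{i<n}(\rho_{i+1}-\rho_i)\phi(\widehat\gamma_i).
\]
Expand \(\phi(z_i)\) about \(\gamma_i\) using~\eqref{eq:corner}, sum by parts, and expand the increments of \(\phi\) along each path. Up to errors \(O(\|\varphi\|/N)\), this gives
\begin{align*}
 A&=\phi(\gamma_n)+\sum_{i<n}\omega_i\,\partial_2\phi(\gamma_i)-\frac12\sum_{i<n}(\omega_{i+1}-\omega_i)^2(\partial_1+\partial_2)\phi(\gamma_i),\\
 \widehat A&=\phi(\gamma_n)+\sum_{i<n}\rho_i\,\partial_2\phi(\widehat\gamma_i)-\sum_{i<n}\rho_i(1-\rho_i)(\partial_1+\partial_2)\phi(\widehat\gamma_i).
\end{align*}
Replacing \(\gamma_i\) by \(\widehat\gamma_i\) in the first line costs \(O(\|\varphi\|\Delta/N)\). The sequence \(\nabla\phi(\widehat\gamma_i)\) has supremum and total variation \(O(\|\varphi\|/N)\). A further summation by parts, with the definition of \(\Delta\), gives \(|A-\widehat A|\le C\|\varphi\|(1+\Delta)/N\). The other paths are treated in the same way, and the necks contribute at most \(\|\varphi\|\nu\).
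\end{proof}

Put \(K_t=K(\zeta_{N^2t})\). Lemma~\ref{lem:static}, with the factor \(N^{o(1)}\) from the conditioning, gives
\begin{equation}\label{eq:Delta}
 \EE\Delta(\zeta_s)\le N^{9/10}\qquad(s\le\overline T).
\end{equation}
Pair~\eqref{eq:decomp} with \(N^{-2}\varphi(\cdot/N)\), take expectations, and use~\eqref{eq:h1} and~\eqref{eq:h2}. By~\eqref{eq:crude}, \eqref{eq:necks} and~\eqref{eq:Delta},
\[
 |\mathcal R_t(\varphi)|\le C\bigl(N^{-1/10}+N^{-2}\EE\cE\bigr)\|\varphi\|\le CN^{-1/10}\|\varphi\|.
\]
Also \(|K_0\triangle D|\le Ch/N\). Lemma~\ref{lem:stable} therefore gives
\begin{equation}\label{eq:hydro}
 \EE|K_t\triangle D_t|\le CN^{-1/50}\qquad(t\le t_*+1).
\end{equation}

\section{Concentration and the limit law}\label{sec:limit}

\begin{lemma}[Pruning is negligible]\label{lem:loss}
We have \(\EE\cE=o(N^{3/2})\), and \(\PP(\cE>xN^{3/2})\le Ce^{-cx^2}\) for \(0\le x\le N\).
\end{lemma}

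\begin{proof}
Put \(t_1=t_*-N^{-1/200}\) and \(\kappa=5\log N\), so that \(|D_{t_1}|=2N^{-1/200}\) and \(\PP(G_\kappa^c)\le N^{-2}\). By~\eqref{eq:freedman}, \eqref{eq:crude}, \eqref{eq:necks} and~\eqref{eq:hydro}, with probability \(1-O(N^{-1/100})\) the event \(G_\kappa\) holds and
\[
 \cE+\sup_{s\le\overline T}|M_s|\le N^{3/2}\log N,\qquad|K_{t_1}\triangle D_{t_1}|\le|D_{t_1}|/10 .
\]
We bound \(L\) on this event.

Until time \(t_1N^2\), the area is at least \(N^{2-1/200}\) by~\eqref{eq:area}. This remains true in the middle of a scan, since a scan changes only \(O(N+L)\) sites. The second bound of Lemma~\ref{lem:piece} shows that the area discarded in this period is at most \(CN^{1+1/200}\log N\).

For any \(x\in K_{t_1}\), the set \(\frac12\bigl(x+(K_{t_1}\cap D_{t_1})\bigr)\) lies in \(K_{t_1}\) and has area at least \(\frac9{40}|D_{t_1}|\). It must therefore meet \(D_{t_1}\), so \(x\in2D_{t_1}-D_{t_1}\). Lemma~\ref{lem:flow} now gives
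\[
 \operatorname{diam}K_{t_1}\le3\operatorname{diam}D_{t_1}\le CN^{-c}.
\]
The box never grows, so \(n\le CN^{1-c}\) from time \(t_1N^2\) onward. By the first bound of Lemma~\ref{lem:piece}, the area discarded later is at most \(CN^{3(1-c)/2}\sqrt{\log N}\).

We have shown that, for some \(c_0>0\),
\begin{equation}\label{eq:fine}
 \PP(L>N^{3/2-c_0})\le N^{-c_0}.
\end{equation}
Recall that \(L\le CN^{3/2}\sqrt{\log N}\) on \(G_\kappa\), and that \(L\le CN^2\) always. Thus~\eqref{eq:fine} gives \(\EE L=o(N^{3/2})\). For the tail of \(L\), choose a large constant \(C_0\). Use~\eqref{eq:fine} when \(1\le x^2\le C_0\log N\), and~\eqref{eq:crude} when \(x^2>C_0\log N\). Both give a bound \(e^{-cx^2}\). Finally, \(U\) is controlled by~\eqref{eq:necks}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
The positivity of \(\sigma_D\) was proved in Lemma~\ref{lem:flow}.

\smallskip
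\noindent\emph{Step 1: Concentration.}
Lemma~\ref{lem:upper} gives the upper tail. For the lower tail we may assume \(N^{3/2}\le s\le t_*N^2\). If \(T\le t_*N^2-s\), then also \(\widetilde T\le t_*N^2-s\). Since \(Nh=o(N^{3/2})\), the identity~\eqref{eq:area} at time \(\overline T\) then forces \(|M_{\overline T}|+C\cE\ge s\). By~\eqref{eq:freedman} and Lemma~\ref{lem:loss}, this has probability at most \(Ce^{-cs^2/N^3}\). This proves~\eqref{eq:tail}.

\smallskip
\noindent\emph{Step 2: Reduction to the martingale.}
We have \(\EE|\zeta_{\overline T}|\le CN^2\,\PP(T>\overline T)=o(1)\). Hence~\eqref{eq:area} and Lemma~\ref{lem:loss} give
\[
 \EE\bigl|\widetilde T\wedge\overline T-t_*N^2-\tfrac12M_{\overline T}\bigr|=o(N^{3/2}).
\]
In particular, \(\EE(\widetilde T\wedge\overline T)=t_*N^2+o(N^{3/2})\). On the other hand, \(T\ge\widetilde T\wedge\overline T\), and \(\EE T\le t_*N^2+CN\) by~\eqref{eq:mean}. The nonnegative difference \(T-\widetilde T\wedge\overline T\) therefore has mean \(o(N^{3/2})\), and
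\begin{equation}\label{eq:reduction}
 \EE\bigl|T-t_*N^2-\tfrac12M_{\overline T}\bigr|=o(N^{3/2}).
\end{equation}

\smallskip
\noindent\emph{Step 3: The variance.}
By~\eqref{eq:qv}, \eqref{eq:h3} and~\eqref{eq:Delta},
\[
 \EE\Bigl|N^{-3}\langle M\rangle_{\overline T}-\int_0^{t_*+1}V(K_t)\,dt\Bigr|\longrightarrow0 .
\]
For \(t<t_*\), equation~\eqref{eq:hydro} and the continuity of \(V\) give \(V(K_t)\to V(D_t)\) in probability. For \(t>t_*\), the set \(K_t\) is empty with probability tending to one. Since \(V(K_t)\) is uniformly bounded, \(N^{-3}\langle M\rangle_{\overline T}\to4\sigma_D^2\) in probability. The jumps of \(N^{-3/2}M\) are at most \(N^{-3/2}\), so the martingale central limit theorem~\cite[Chapter~VIII]{js} gives \(N^{-3/2}M_{\overline T}\Rightarrow2\sigma_DZ_1\). With~\eqref{eq:reduction}, this proves the limit law.

\smallskip
\noindent\emph{Step 4: The shape.}
For \(t\le\overline T\), subtract the expectation of~\eqref{eq:area} from~\eqref{eq:mean}. Since \(\zeta_t\subset\eta_t\) and \(\widetilde T\le T\), we get \(\EE|\eta_t\setminus\zeta_t|=o(N^{3/2})\), uniformly in \(t\). The cells of \(\zeta_t\) fill their convex hull up to an area \(O(N\Delta(\zeta_t))\). Thus~\eqref{eq:Delta} and~\eqref{eq:hydro} imply~\eqref{eq:shape}. For \(t>\overline T\), the estimate follows from the upper tail.
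\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
The filled square of side \(N\) is \((N-1)[0,1]^2\cap\Z^2\). Replacing \(N-1\) by \(N\) changes the centring by \(O(N)\), so Theorem~\ref{thm:convex} gives the limit law. By~\eqref{eq:tail}, every fixed exponential moment of \(|T_N-N^2/2|/N^{3/2}\) is bounded for large \(N\). All moments and exponential moments therefore converge. The variable \(\max(Z_1,Z_2)\) has mean \(1/\sqrt\pi\) and variance \(1-1/\pi\), and \(\tau(N)=\EE T_N\) by monotonicity.

To evaluate \(\sigma\), take \(D=[-\frac12,\frac12]^2\). By uniqueness, \(D_t\) has the symmetries of the square. Parametrise its boundary from \((0,w)\) to \((w,0)\) with velocity \((1-\rho,-\rho)\), where \(w=w(t)\). Then \(\int\rho\,du=w\) and \(\int\rho(1-\rho)\,du=V(D_t)/4\). Integration by parts, with \(\rho\) running from \(0\) to \(1\), gives
\[
 \Lambda_{D_t}(|x_1|+|x_2|)=2\int(x_1+x_2)\,d\rho=2\Bigl(w-\int\rho(1-2\rho)\,du\Bigr)=4w-V(D_t).
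\]
By~\eqref{eq:flow}, the integral of this quantity over \([0,\frac12]\) is \(\int_D(|x_1|+|x_2|)=\frac12\). Hence \(\sigma^2=\int_0^{1/2}w(t)\,dt-\frac18\). Convexity and symmetry give \(2w^2\le|D_t|=1-2t\le4w^2\), and clearly \(w\le\frac12\). These inequalities imply \(\frac16\le\int_0^{1/2}w(t)\,dt\le\frac5{24}\), which is the stated range for \(\sigma^2\).
\end{proof}

\section{Concluding remarks and open problems}\label{sec:remarks}

\begin{enumerate}
\item \emph{Nonconvex droplets.} For smooth nonconvex domains, the first-order law under clocks is proved in~\cite{lst2}. It is natural to expect Theorem~\ref{thm:convex} to extend to these domains, with the same variance formula. Our proof does not give this. An increasing law forces the droplet to be nearly convex, so the early evolution would need a different argument.
\item \emph{The variance constant.} Equation~\eqref{eq:sigma} determines \(\sigma_D\) from a deterministic flow. We do not have a closed form for it, even for the square.
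\item \emph{Rates and large deviations.} We have not optimised the exponent \(1/50\) in~\eqref{eq:shape}. Inequality~\eqref{eq:tail} bounds the probability of a deviation of order \(N^2\) by \(e^{-cN}\), but does not identify a rate function. Nor does it address the earliest possible extinction round, which is studied in~\cite[Theorem~1.2]{yz}.
\end{enumerate}

\end{document}
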